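\documentclass[10pt, a4paper, reqno]{amsart}

\usepackage{amsmath, amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Kv}{\overline{K}_v}
\newcommand{\EE}{\mathbb{E}}
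\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\begin{abstract}
We prove that the canonical height of a random product in a connected non-solvable algebraic group over $\Qbar$ grows at least linearly, at a speed that is bounded from below independently of the field of definition. The bound depends only on the dimension of the group and, linearly, on the probability with which the factors avoid cosets of proper algebraic subgroups. The factors need not be identically distributed.

In particular, there is a uniform gap for the average over all places of the top Lyapunov exponent. This strengthens Breuillard's height gap theorem, which concerns the joint spectral radius. We also show that all but an exponentially small proportion of the words in a Zariski dense generating set of a simple group have, up to a uniform constant, the largest possible height.
\end{abstract}

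\title[On the height gap theorem for random products]
{On the height gap theorem for random products in algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section{Introduction}

All algebraic groups in this article are defined over $\Qbar$, and $h$ denotes the absolute logarithmic Weil height. If $g$ is a matrix with eigenvalues $\lambda_1, \ldots, \lambda_N \in \Qbar$, we write $\hat h(g) = h([1 : \lambda_1 : \cdots : \lambda_N])$.

Schmidt and van Santen \cite{SvS} attach to a connected algebraic group $G$ a canonical height $\hat h_G$, which is comparable to $\hat h$ for $G = \GL_N$, and they prove Manin--Mumford and Bogomolov theorems for it. These results concern one element at a time and are obtained by passing to a commutative subgroup. A basic question that cannot be treated in this way is how large the canonical height is on the subgroup generated by \emph{several} elements. In a commutative group it can be arbitrarily small on all words of a given length. Breuillard discovered that solvable groups are essentially the only source of this phenomenon.

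For a number field $K$ and a function $f$ on its places we abbreviate
\[
  \int f = \sum_v \frac{[K_v : \QQ_v]}{[K : \QQ]} \, f(v) \, .
\]
The \emph{normalized height} of a finite set $F \subseteq \GL_N(K)$ is $\hat h(F) = \int \log^+ \rho_v(F)$, where $\rho_v(F) = \lim_n \max_{g \in F^n} \|g\|_v^{1/n}$ is the joint spectral radius.

\begin{theorem}[{Breuillard \cite{Bre}, see also \cite[Theorem~1.1]{CHL}}]
\label{Thm.Gap}
For every $N$ there is $\varepsilon(N) > 0$ such that $\hat h(F) \geq \varepsilon(N)$ for every finite symmetric set $F \subseteq \GL_N(\Qbar)$ that generates a group which is not virtually solvable.
\end{theorem}

This theorem underlies the uniform Tits alternative, the arithmetic Margulis lemma \cite{FHR}, and the uniform anti-concentration of random walks proved by Becker and Breuillard \cite{BB}. For a refinement in arithmetic lattices, see \cite{BH}.

Theorem~\ref{Thm.Gap} speaks about extremal words. It produces \emph{some} word of large height, and leaves open whether such words are typical. Typical words are governed by the top Lyapunov exponents
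\[
  \lambda_v(\mu) = \lim_{n \to \infty} \frac1n \, \EE \log \|w_n\|_v \, ,
  \qquad \ell(\mu) = \int \lambda_v(\mu) \, ,
\]
where $\mu$ is a finitely supported probability measure on $\GL_N(K)$ and $w_n$ is a product of $n$ independent elements of law $\mu$. The next example shows that one cannot pass from $\rho_v$ to $\lambda_v$ one place at a time.

\begin{example}
\label{Exa.Intro}
For $t \in \QQ$, let $\mu_t$ give mass $1/4$ to each of
\[
 \begin{pmatrix} 2 & 0 \\ 0 & 1/2 \end{pmatrix}, \quad
 \begin{pmatrix} 1/2 & 0 \\ 0 & 2 \end{pmatrix}, \quad
 \begin{pmatrix} 1 & t \\ 0 & 1 \end{pmatrix}, \quad
 \begin{pmatrix} 1 & 0 \\ t & 1 \end{pmatrix}.
\]
For $t \neq 0$ these matrices generate a Zariski dense subgroup of $\SL_2$, and their joint spectral radius at the real place is at least $2$. However, $\lambda_\infty(\mu_t)$ is non-negative, upper semicontinuous in $t$, and zero for $t = 0$. Hence it tends to $0$ with $t$.
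\end{example}

We show that the gap nevertheless survives on average over the places. As in \cite{BB}, we measure the non-degeneracy of a random element $X$ of $G(\Qbar)$, or of its law, by
\[
  \beta(X) = 1 - \sup \PP(X \in gH) \, ,
\]
where $g$ runs through $G(\Qbar)$ and $H$ through the proper algebraic subgroups of $G$. Our first main result is the following.

\begin{maintheorem}[see Theorem~\ref{Thm.Expectation}]
\label{Main.A}
Let $G$ be a connected algebraic group that is not solvable. There are $c, C > 0$, depending only on $\dim G$, such that for all independent random elements $X_1, \ldots, X_n$ of $G(\Qbar)$ with $\sum_i \beta(X_i) \geq C$ we have
\[
  \EE \, \hat h\bigl(\Ad(X_1 \cdots X_n)\bigr) \geq c \sum_{i=1}^n \beta(X_i) \, .
\]
\end{maintheorem}

There is no assumption on the degrees, the heights or the number of the values of the $X_i$. The same inequality holds for $\hat h_G$, with constants depending on $G$ and on the choice of $\hat h_G$, see Remark~\ref{Rem.hG}. For identically distributed factors we obtain a uniform arithmetic form of Furstenberg's positivity theorem \cite{Fur}.

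\begin{maintheorem}[see \S\ref{Subsect.Lyapunov}]
\label{Main.B}
Let $G \subseteq \SL_N$, $N \geq 2$, be a connected algebraic subgroup that acts irreducibly. There is $c > 0$, depending only on $N$, such that
\[
  \ell(\mu) \geq c \, \beta(\mu)
\]
for every finitely supported probability measure $\mu$ on $G(\Qbar)$.
\end{maintheorem}

The dependence on $\beta$ is optimal: replacing $\mu$ by $(1-t)\delta_1 + t\mu$ multiplies $\ell$ by $t$, and multiplies $\beta$ by at least $t$. If $\beta(\mu) > 0$, then $\ell(\mu)$ is the almost sure limit of $\hat h(w_n)/n$, by the law of large numbers for the spectral radius (see \cite[Chapter~14]{BQ} and \cite{AS}). So Theorem~\ref{Main.B} is a statement about almost every infinite word. Corollary~\ref{Cor.GLd} extends the gap to all groups that are not virtually solvable, and Corollary~\ref{Cor.Lattice} shows that the drift of a random walk in an arithmetic lattice is at least proportional to the degree of the defining field.

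Our third result controls the exceptional words.

\begin{maintheorem}[see Theorem~\ref{Thm.LD}]
\label{Main.C}
Let $G$ be as in Theorem~\ref{Main.B}. Let $F \subseteq G(\Qbar)$ be a finite set that contains $1$ and generates a Zariski dense subgroup. There are $c, C > 0$, depending only on $N$ and $|F|$, such that for every $n$ all but a proportion at most $Ce^{-cn}$ of the $|F|^n$ words $w$ of length $n$ in $F$ satisfy
\[
  c \, n \, \hat h(F) \leq \hat h(w) \leq n \, \hat h(F) \, .
\]
\end{maintheorem}

Let us compare this with what was known. Furstenberg's theorem gives $\lambda_v(\mu) > 0$ at the places where the walk is unbounded, with no uniformity in $\mu$. Its non-stationary versions \cite{Gol, GK} also concern a single place, where Example~\ref{Exa.Intro} rules out a bound in terms of $\beta$. Becker and Breuillard \cite{BB} show that a random walk leaves proper subvarieties at a uniform exponential rate. Combined with a count of the points of bounded height in $G(K)$, this gives a lower bound for $\ell(\mu)$ that decays like $1/[K : \QQ]$, as in Lehmer's problem. Theorem~\ref{Main.B} removes the degree. Note that the elements of $G(\Qbar)$ of bounded height form a Zariski dense set, so that they cannot be avoided by avoiding a subvariety.

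\smallskip

The proof compares two quantities attached to a random matrix $Y$. At each place, $Y$ moves a base point to a cloud of points in the symmetric space or the building. The \emph{spread} $R(Y)$ measures, on average over the places, how far this cloud is from a single point, and the \emph{defect} $J(Y)$ measures how far it is from a flat. Theorem~\ref{Thm.Gap} bounds the spread from below. Non-positive curvature then makes it grow like $\sqrt n$, and no more can be expected at a single place, again by Example~\ref{Exa.Intro}. The two new ingredients are that the defect is superadditive up to a constant (Lemma~\ref{Lem.Superadditive}), and that by the product formula a large spread forces a large defect after one further step (Lemma~\ref{Lem.NotFlat}). Together they turn diffusive growth into linear growth.

Two limitations should be pointed out. We use Theorem~\ref{Thm.Gap} as an input and do not improve the dependence of $\varepsilon(N)$ on $N$. Moreover, in the full generality of Theorem~\ref{Main.A} we bound only the expectation. The exponential estimate needs control of the number of letters or of their heights, and its last step relies on \cite{BB}.

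\section{Preliminaries}

\begin{notation}
From now on $N \geq 2$, and $G \subseteq \SL_N$ is a connected algebraic subgroup that acts irreducibly, unless stated otherwise. By Burnside's theorem $G$ spans the matrix algebra $\Mat_N$. The letters $c, C$ denote positive constants that depend only on $N$ and may change from line to line. A \emph{random matrix} is a random variable with finitely many values in $\SL_N(K)$, where $K$ is a number field that contains the entries of all matrices under consideration.
\end{notation}

\subsection{Norms and frames}

Let $v$ be a place of $K$ and let $\Kv$ be an algebraic closure of $K_v$, with the absolute value extending the usual one of $\QQ_v$. We put $\one_\infty(v) = 1$ if $v$ is archimedean and $\one_\infty(v) = 0$ otherwise, so that $\int \one_\infty = 1$. On $\Kv^N$ we use the standard Hermitian norm in the first case and the maximum norm in the second. Linear maps carry the operator norm.

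If $g \in \SL_N(\Kv)$ has singular values $s_1, \ldots, s_N$ (the absolute values of the diagonal entries in a Cartan decomposition), we set
\[
  |g|_v = \Bigl( \sum_{a=1}^N (\log s_a)^2 \Bigr)^{1/2} .
\]
Then $|g^{-1}|_v = |g|_v$, $|gg'|_v \leq |g|_v + |g'|_v$ and
\begin{equation}
\label{Eq.Compare}
  0 \leq \log \|g\|_v \leq |g|_v \leq N \log \|g\|_v \, .
\end{equation}
The number $d(P, P') = |P P'^{-1}|_v$ is the distance between the norms $\|P \cdot \|_v$ and $\|P' \cdot\|_v$ in the symmetric space of $\SL_N(\mathbb{C})$, or in the Bruhat--Tits building of $\SL_N$ over a finite extension of $K_v$. These are proper $\mathrm{CAT}(0)$ spaces, see \cite[Chapter~II.10]{BrH}, and right multiplication acts on them by isometries. Every point of such a building is a limit of norms $\|P \cdot\|_v$ with $P \in \SL_N(\Kv)$.

A \emph{frame} is a family $P = (P_v)_v$ with $P_v \in \SL_N(\Kv)$ and $P_v = 1$ for almost all $v$.

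\subsection{Matrices in general position}

We say that $x_1, \ldots, x_k \in \SL_N(K)$, $k \geq N^2$, are in \emph{general position} if any $N^2$ of them form a basis of $\Mat_N$.

\begin{lemma}
\label{Lem.Cramer}
Let $x_1, \ldots, x_k$ be in general position and let $P$, $Q$ be frames. At the place $v$ put $z_i = P_v x_i Q_v$ and $t_v = \sum_i |z_i|_v$. There are numbers $e_v \geq t_v + \one_\infty(v)$ with the following properties.
\begin{enumerate}[leftmargin=*]
\item \label{Lem.Cramer1} If $\Phi$ is a linear map from $\Mat_N(\Kv)$ to $\Kv$, $\Kv^N$ or $\Mat_N(\Kv)$, then
\[
  \|\Phi(z_i)\|_v \geq \exp(-C e_v) \, \|\Phi\|_v
\]
for all $i$, with fewer than $N^2$ exceptions.
\item \label{Lem.Cramer2} $\int e_v \leq C_k \bigl( \int t_v + 1 \bigr)$, where $C_k$ depends only on $N$ and $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a set $I$ of $N^2$ indices, let $\Delta_I \in K^\ast$ be the determinant of $(x_i)_{i \in I}$ with respect to the matrix units. It is also the determinant of $(z_i)_{i \in I}$, since $\det P_v = \det Q_v = 1$. Put
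\[
  e_v = t_v + \one_\infty(v) + \sum_I \log^+ |\Delta_I|_v^{-1} \, .
\]

\eqref{Lem.Cramer1}: By Cramer's rule, every matrix of norm at most $1$ is a linear combination of $(z_i)_{i \in I}$ with coefficients of absolute value at most $\exp(C e_v)$. So every $I$ contains an index for which the inequality holds.

\eqref{Lem.Cramer2}: The product formula gives $\int \log^+ |\Delta_I|_v^{-1} = \int \log^+ |\Delta_I|_v$, and $\log^+ |\Delta_I|_v \leq t_v + C \one_\infty(v)$.
\end{proof}

There is an integer $\iota = \iota(N)$ such that every virtually solvable subgroup of $\GL_N(\Qbar)$ has a triangularizable subgroup of index at most $\iota$. This follows from the theorems of Jordan, Platonov and Mal'cev, see \cite[Chapters~3 and~10]{Weh}. We fix
\[
  k_0 = N^2 \max(N+1, \iota) \, .
\]

\begin{definition}
A random matrix $X$ is \emph{generic} if $k_0$ independent copies of $X$ are in general position with probability at least $1/2$.
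\end{definition}

\subsection{Products are generic}

The next lemma is a weak form of the anti-concentration theorem of \cite{BB}. It has a short proof along the lines of Furstenberg's argument \cite{Fur} that stationary measures do not charge subspaces.

\begin{lemma}
\label{Lem.Generic}
For all $k \geq N^2$ and $\eta > 0$ there is $B = B(N, k, \eta)$ with the following property. If $X_1, \ldots, X_n$ are independent random matrices with values in $G$ and $\sum_i \beta(X_i) \geq B$, then $k$ independent copies of $X_1 \cdots X_n$ are in general position with probability at least $1 - \eta$. In particular, $X_1 \cdots X_n$ is generic if $\sum_i \beta(X_i) \geq B_0 := B(N, k_0, 1/2)$.
\end{lemma}

\begin{proof}
For a subspace $W \subseteq \Mat_N(\Qbar)$ let $f_i(W) = \PP(X_1 \cdots X_i \in W)$, so that $f_i(W) = \EE f_{i-1}(W X_i^{-1})$. Let $m_r(i)$ be the supremum of $f_i(W)$ over all $W$ of dimension at most $r$. It does not increase with $i$, and $m_0 = 0$. General position fails with probability at most $\binom{k}{N^2} N^2 m_{N^2-1}(n)$. By induction on $r$ it is therefore enough to show the following, for $1 \leq r < N^2$, $0 < \vartheta < 1$ and $a < b$:
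\[
  m_{r-1}(a) \leq \vartheta^2/20 \ \textrm{ and } \ m_r(b) > \vartheta
  \quad \Longrightarrow \quad \sum_{a < i \leq b} \beta(X_i) \leq 1000 \, \vartheta^{-5} \, .
\]

For $a \leq i \leq b$ consider the function $u_i = \max(f_i - \vartheta/2, 0)$ on the set of $r$-dimensional subspaces. Its support has at most $5/\vartheta$ elements. Indeed, two distinct such subspaces meet in a set of probability at most $\vartheta^2/20$, so the union of $\lceil 4/\vartheta \rceil$ subspaces of the support would have probability at least $2 - 25/40 > 1$. Hence $\|u_i\|_2^2 \leq 5/\vartheta$.

Let $a < i \leq b$. The function $u_{i-1}$ takes the value $0$ and a value above $\vartheta/2$. So two consecutive values of it differ by at least $\vartheta^2/10$. Let $\mathcal{A}$ be the finite non-empty set of subspaces whose value lies above this gap. Its stabilizer in $G$ under right multiplication is a proper algebraic subgroup. Otherwise the connected group $G$ would fix each $W \in \mathcal{A}$, and $W$ would be a proper right ideal of $\Mat_N$ containing an invertible matrix.

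Thus, for an independent copy $X_i'$ of $X_i$, we have $\mathcal{A} X_i \neq \mathcal{A} X_i'$ with probability at least $\beta(X_i)$. In this case the translates $u$ and $u'$ of $u_{i-1}$ by $X_i$ and $X_i'$ satisfy $\|u - u'\|_2 \geq \vartheta^2/10$. By Jensen's inequality $0 \leq u_i \leq \EE u$, and so
\[
  \|u_i\|_2^2 \leq \|\EE u\|_2^2 = \|u_{i-1}\|_2^2 - \tfrac12 \, \EE \|u - u'\|_2^2
  \leq \|u_{i-1}\|_2^2 - \frac{\vartheta^4}{200} \, \beta(X_i) \, .
\]
Summing over $i$ gives the claim.
\end{proof}

\section{The spread of a random matrix}

\begin{definition}
The \emph{spread} of a random matrix $Y$ is $R(Y) = \int R_v(Y)$, where
\[
  R_v(Y) = \inf_{P, Q \in \SL_N(\Kv)} \EE \, |P Y Q|_v \, .
\]
\end{definition}

For almost all $v$ the infimum is $0$ and is attained at $P = Q = 1$. Hence $R(Y)$ is the infimum of $\EE \int |P_v Y Q_v|_v$ over all pairs of frames. If $Y$ and $Y'$ are independent, then conditioning on one of them shows that
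\begin{equation}
\label{Eq.Monotone}
  R(YY') \geq \max\bigl(R(Y), R(Y')\bigr) \, .
\end{equation}

The following lemma is the only place where we appeal to Theorem~\ref{Thm.Gap}.

\begin{lemma}
\label{Lem.SpreadGap}
There is $\varepsilon > 0$, depending only on $N$, such that $R(X) \geq \varepsilon$ for every generic random matrix $X$.
\end{lemma}

\begin{proof}
Let $x_1, \ldots, x_{k_0}$ be in general position and let $F = \{ x_i^{-1} x_j \}_{i,j}$. The group generated by $F$ is not virtually solvable. Otherwise $N^2$ of the $x_i$ would lie in one coset of a triangularizable group, and thus in a proper subspace of $\Mat_N$. For any frames $P$, $Q$, Theorem~\ref{Thm.Gap} now gives
\[
  \varepsilon(N) \leq \hat h(F) \leq \int \max_{i,j} \, \log \|Q_v^{-1} x_i^{-1} x_j Q_v\|_v
  \leq \sum_{i=1}^{k_0} \int |P_v x_i Q_v|_v \, .
\]
Apply this to independent copies of $X$ and take expectations. It follows that $\varepsilon(N)/2 \leq k_0 R(X)$.
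\end{proof}

Next we prove diffusive growth. This is a probabilistic counterpart of a displacement estimate of Breuillard \cite[Proposition~2.9]{Bre}. For similar uses of barycenters, see \cite{NS}.

\begin{prop}
\label{Prop.Diffusive}
If $Y_1, \ldots, Y_n$ are independent random matrices, then
\[
  R(Y_1 \cdots Y_n) \geq \frac{1}{600 \sqrt n} \sum_{j=1}^n R(Y_j) \, .
\]
\end{prop}

\begin{proof}
We prove the inequality at each place $v$. Let $T > R_v(Y_1 \cdots Y_n)$ and choose $P$, $Q$ with $\EE |P Y_1 \cdots Y_n Q|_v \leq T$. We work in the symmetric space, or in the building over a finite extension of $K_v$ over which $P$ and $Q$ are defined. Consider the random points $Z_j = P Y_1 \cdots Y_j$ and the functions
\[
  f_j(x) = \EE \sqrt{T^2 + d(Z_j, x)^2} \, , \qquad 0 \leq j \leq n \, .
\]
Let $y_j$ be a point at which $f_j$ attains its minimum $F_j$. By independence,
\begin{equation}
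\label{Eq.Fj}
  F_j = \EE f_{j-1}(y_j Y_j^{-1}) \, .
\end{equation}
Hence $T = F_0 \leq F_1 \leq \cdots \leq F_n \leq f_n(Q^{-1}) \leq 2T$. In particular $d(Z_j, y_j) \leq 4T$ with probability at least $1/2$.

Let $u$ be the squared distance to a fixed point, restricted to a geodesic of unit speed. In a $\mathrm{CAT}(0)$ space $u'' \geq 2$ in the sense of distributions, and $u'^2 \leq 4u$. Therefore
\[
  \bigl( \sqrt{T^2 + u} \, \bigr)'' \geq \frac{T^2}{(T^2 + u)^{3/2}} \, .
\]
So $f_j$ is convex. Along a geodesic issuing from $y_j$, and up to distance $T$, we have $f_j'' \geq \frac12 \cdot 26^{-3/2} \, T^{-1} \geq (266\,T)^{-1}$. It follows that for every point $x$
\[
  f_j(x) - F_j \geq \frac{\psi(d(x, y_j))}{532} \, , \quad \textrm{where} \ \psi(s) = \min(s^2/T, s) \, .
\]

Put $d_j = d(y_{j-1} Y_j, y_j)$. By~\eqref{Eq.Fj} we get $\sum_j \EE \psi(d_j) \leq 532 (F_n - F_0) \leq 532 \, T$. Since $s \leq T/\sqrt n + \sqrt n \, \psi(s)$ for all $s \geq 0$, we conclude that
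\[
  \sum_{j=1}^n R_v(Y_j) \leq \sum_{j=1}^n \EE d_j \leq 533 \sqrt n \, T \, . \qedhere
\]
\end{proof}

\section{Linear growth of the spread}

In this section we remove the factor $\sqrt n$ from Proposition~\ref{Prop.Diffusive} when the factors are generic.

\begin{theorem}
\label{Thm.Linear}
If $Y_1, \ldots, Y_n$ are independent generic random matrices, then
\[
  R(Y_1 \cdots Y_n) \geq c \sum_{i=1}^n R(Y_i) \, .
\]
\end{theorem}

We first introduce the defect and show that it is superadditive. Then we bound it from below in terms of the spread, and finally we prove the theorem.

\subsection{The defect}

For $g \in \SL_N(\Kv)$ with columns $g_1, \ldots, g_N$, let
\[
  \theta_v(g) = \sum_{a=1}^N \log \|g_a\|_v \, .
\]
Hadamard's inequality and~\eqref{Eq.Compare} give $0 \leq \theta_v(g) \leq N |g|_v$.

\begin{definition}
The \emph{defect} of a random matrix $Y$ is $J(Y) = \int J_v(Y)$, where
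\[
  J_v(Y) = \inf_{P, Q \in \SL_N(\Kv)} \EE \, \theta_v(P Y Q) \, .
\]
\end{definition}

Thus $J_v(Y)$ is small if, for some $P$, the random norms $\|P Y \cdot\|_v$ have a common basis that is almost orthogonal. Clearly $J(Y) \leq N R(Y)$. Let $\kappa = \frac N2 \log N$.

\begin{lemma}
\label{Lem.Superadditive}
If $Y$ and $Y'$ are independent random matrices, then
\[
  J(YY') \geq J(Y) + J(Y') - \kappa \, .
\]
\end{lemma}

\begin{proof}
Fix $v$, $P \in \SL_N(\Kv)$ and $\eta > 0$. For $\xi \in \Kv^N \setminus \{0\}$ let $\varphi(\xi) = \EE \log \|P Y \xi\|_v$. Although $\exp \varphi$ need not be a norm, we can choose an Auerbach basis for it. Let $j$ be the infimum of $\sum_a \varphi(b_a)$ over all bases $b_1, \ldots, b_N$ of determinant $1$, so that $j \geq J_v(Y)$. Take such a basis with $\sum_a \varphi(b_a) \leq j + \eta$. The value group of $\Kv$ is dense, so after multiplying the $b_a$ by scalars with product $1$ we may assume that $\varphi(b_a) \geq j/N - \eta$ for all $a$.

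Let $\xi = \sum_a \xi_a b_a$ with $\xi_a \neq 0$ for some index $a$. Replacing $b_a$ by $\xi/\xi_a$ gives another basis of determinant $1$. Therefore $\varphi(\xi) \geq \log |\xi_a|_v + \varphi(b_a) - \eta$. We choose $a$ such that $|\xi_a|_v$ is maximal. With $B$ the matrix with columns $b_1, \ldots, b_N$, this yields
\[
  \varphi(\xi) \geq \log \|B^{-1} \xi\|_v + \frac{J_v(Y) - \kappa \one_\infty(v)}{N} - 2\eta
  \qquad \textrm{for all $\xi \neq 0$} \, .
\]
Apply this to the columns of $Y'Q$, where $Q \in \SL_N(\Kv)$ is arbitrary. We get
\[
  \EE \, \theta_v(P Y Y' Q) \geq \EE \, \theta_v(B^{-1} Y' Q) + J_v(Y) - \kappa \one_\infty(v) - 2N\eta \, .
\]
Hence $J_v(YY') \geq J_v(Y') + J_v(Y) - \kappa \one_\infty(v)$, and we sum over $v$.
\end{proof}

\subsection{A large spread forces a large defect}

\begin{lemma}
\label{Lem.NotFlat}
If $Y$ and $X$ are independent random matrices and $X$ is generic, then
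\[
  R(Y) \leq C \bigl( J(YX) + R(X) \bigr) \, .
\]
\end{lemma}

This rests on the following deterministic statement: a norm for which many generic translates of one basis are almost orthogonal is confined to a bounded region, and this region does not depend on the basis.

\begin{lemma}
\label{Lem.Local}
In the situation of Lemma~\ref{Lem.Cramer} with $k = k_0$, we have for every place $v$ and all $A, B \in \SL_N(\Kv)$
\[
  |A P_v^{-1}|_v \leq C \Bigl( e_v + \sum_{i=1}^{k_0} \theta_v(A x_i B) \Bigr) \, .
\]
\end{lemma}

\begin{proof}
Let $\theta_i = \theta_v(A x_i B)$ and $L = e_v + \sum_i \theta_i$. Write $A x_i B = U_i D_i$, where the columns of $U_i$ have norm $1$ and $D_i$ is diagonal with entries $d_{i,1}, \ldots, d_{i,N}$. Then $|\det D_i|_v = |\det U_i|_v^{-1} = \exp(\theta_i)$. By Cramer's rule $\|U_i^{\pm 1}\|_v \leq \exp(CL)$.

Put $T = A P_v^{-1}$ and consider the following $N+1$ linear maps on $\Mat_N(\Kv)$:
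\[
  \Phi_0(z) = T z z_1^{-1} T^{-1} \, , \qquad
  \Phi_a(z) = \bigl( B^{-1} Q_v z_1^{-1} z \, Q_v^{-1} B \bigr)_{aa} \quad (1 \leq a \leq N) \, .
\]
We have $\|\Phi_0\|_v = \|T\|_v \|z_1^{-1} T^{-1}\|_v \geq \|T\|_v$. For $a \geq 1$ we have $\Phi_a(z_1) = 1$, and hence $\|\Phi_a\|_v \geq \exp(-t_v)$. Since $k_0 \geq (N+1)N^2$, Lemma~\ref{Lem.Cramer}\eqref{Lem.Cramer1} provides a single index $i$ with
\begin{equation}
\label{Eq.GoodIndex}
  \|\Phi_0(z_i)\|_v \geq \exp(-CL) \|T\|_v \quad \textrm{and} \quad
  |\Phi_a(z_i)|_v \geq \exp(-CL) \quad \textrm{for all $a \geq 1$} \, .
\end{equation}

Now $B^{-1} Q_v z_1^{-1} z_i Q_v^{-1} B = B^{-1} x_1^{-1} x_i B = D_1^{-1} U_1^{-1} U_i D_i$. Therefore
\[
  \Phi_a(z_i) = \frac{d_{i,a}}{d_{1,a}} \, (U_1^{-1} U_i)_{aa} \, ,
\]
and~\eqref{Eq.GoodIndex} gives $|d_{i,a}/d_{1,a}|_v \geq \exp(-CL)$ for all $a$. The product of these $N$ ratios has absolute value $\exp(\theta_i - \theta_1) \leq \exp(L)$. So each of them also has absolute value at most $\exp(CL)$. Consequently
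\[
  \Phi_0(z_i) = A x_i x_1^{-1} A^{-1} = U_i D_i D_1^{-1} U_1^{-1}
\]
has norm at most $\exp(CL)$. By~\eqref{Eq.GoodIndex} we get $\log \|T\|_v \leq CL$, and the lemma follows from~\eqref{Eq.Compare}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lem.NotFlat}]
By Lemma~\ref{Lem.SpreadGap} we have $R(X) \geq \varepsilon$. Choose frames $P$, $Q$ with $\EE \int |P_v X Q_v|_v \leq 2R(X)$. Let $x_1, \ldots, x_{k_0}$ be copies of $X$ that are independent of each other and of $Y$, and let $\mathcal{G}$ be the event that they are in general position. By Lemma~\ref{Lem.Cramer}\eqref{Lem.Cramer2},
\begin{equation}
\label{Eq.Error}
  \int \EE ( \one_{\mathcal{G}} \, e_v ) \leq C (R(X) + 1) \leq C R(X) \, .
\end{equation}
Fix $v$ and $A, B \in \SL_N(\Kv)$. On $\mathcal{G}$ we apply Lemma~\ref{Lem.Local} to $AY$ and $B$. As $\mathcal{G}$ is independent of $Y$, taking expectations gives
\[
  \tfrac12 R_v(Y) \leq \PP(\mathcal{G}) \, \EE |A Y P_v^{-1}|_v
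  \leq C \, \EE ( \one_{\mathcal{G}} \, e_v ) + C k_0 \, \EE \, \theta_v(A Y X B) \, .
\]
It remains to take the infimum over $A$ and $B$, to sum over $v$ and to use~\eqref{Eq.Error}.
\end{proof}

\subsection{The proof of linear growth}

\begin{proof}[Proof of Theorem~\ref{Thm.Linear}]
Let $r_i = R(Y_i) \geq \varepsilon$. By Lemma~\ref{Lem.NotFlat} there are constants $c_1 > 0$ and $C_1 \geq 1$, depending only on $N$, such that for every random matrix $Y$ independent of $Y_i$
\begin{equation}
\label{Eq.Closing}
  R(Y) \geq C_1 r_i \quad \Longrightarrow \quad J(Y Y_i) - \kappa \geq c_1 R(Y) \, .
\end{equation}
Let $m = \lceil (1200 \, C_1)^2 \rceil$.

We cut $\{1, \ldots, n\}$ into consecutive intervals. Suppose that an interval starts at $a$, and write $Z_i = Y_a \cdots Y_i$. We end it at the first index $b > a$ with $R(Z_{b-1}) \geq C_1 r_b$ and then call it \emph{complete}. If there is no such index, the interval ends at $n$.

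\begin{claim}
If $R(Z_{i-1}) < C_1 r_i$ for all $a < i \leq b$, then $r_a + \cdots + r_b \leq 2m \, R(Z_b)$.
\end{claim}

Indeed, by~\eqref{Eq.Monotone} the sequence $R(Z_i)$ is non-decreasing and $r_i \leq R(Z_i)$. For $a + m \leq i \leq b$, Proposition~\ref{Prop.Diffusive} gives
\[
  R(Z_i) \geq R(Y_{i-m+1} \cdots Y_i) \geq \frac{1}{600 \sqrt m} \cdot \frac{m \, R(Z_{i-m})}{C_1}
  \geq 2 R(Z_{i-m}) \, .
\]
The claim follows by summing a geometric series.

For a complete interval $\{a, \ldots, b\}$, the claim applies to $b-1$ and shows that $r_a + \cdots + r_b \leq (2m+1) R(Z_{b-1})$. By~\eqref{Eq.Closing} we get
\[
  J(Y_a \cdots Y_b) - \kappa \geq c \, (r_a + \cdots + r_b) \, .
\]
Let $\{1, \ldots, n'\}$ be the union of the complete intervals. Then Lemma~\ref{Lem.Superadditive} yields
\[
  N R(Y_1 \cdots Y_{n'}) \geq J(Y_1 \cdots Y_{n'}) \geq c \, (r_1 + \cdots + r_{n'}) \, .
\]
If $n' < n$, the claim also gives $2m \, R(Y_{n'+1} \cdots Y_n) \geq r_{n'+1} + \cdots + r_n$. By~\eqref{Eq.Monotone}, both spreads are at most $R(Y_1 \cdots Y_n)$. This proves the theorem.
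\end{proof}

\section{Canonical heights and Lyapunov exponents}

\subsection{From the spread to the eigenvalues}

For $g \in \SL_N(K)$ let $\rho_v(g) \geq 1$ be the spectral radius at $v$. Then $\hat h(g) = \int \log \rho_v(g)$. We pass from norms to eigenvalues by means of traces.

\begin{lemma}
\label{Lem.Trace}
In the situation of Lemma~\ref{Lem.Cramer}, every $g \in \SL_N(K)$ satisfies
\[
  \int \log \|Q_v^{-1} g P_v^{-1}\|_v \leq C \int e_v + \sum_{i=1}^k \hat h(x_i g) \, .
\]
\end{lemma}

\begin{proof}
The linear form $\Phi(z) = \tr(z \, Q_v^{-1} g P_v^{-1})$ has norm at least $\|Q_v^{-1} g P_v^{-1}\|_v$. Moreover $|\Phi(z_i)|_v = |\tr(x_i g)|_v \leq N^{\one_\infty(v)} \rho_v(x_i g)$. Now apply Lemma~\ref{Lem.Cramer}\eqref{Lem.Cramer1} and sum over $v$.
\end{proof}

\begin{theorem}
\label{Thm.Expectation}
If $X_1, \ldots, X_n$ are independent random elements of $G(\Qbar)$ with $\sum_i \beta(X_i) \geq C$, then
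\[
  \EE \, \hat h(X_1 \cdots X_n) \geq c \sum_{i=1}^n \beta(X_i) \, .
\]
\end{theorem}

\begin{proof}
The set $G(\Qbar)$ is countable, $\hat h$ is non-negative and $\beta$ is continuous in total variation. By conditioning each $X_i$ on a finite set of probability close to $1$, we may thus assume that each $X_i$ has finitely many values.

Let $B = \sum_i \beta(X_i)$. Since $\beta \leq 1$, we can split the product into $s = \lfloor B/(B_0+1) \rfloor$ consecutive blocks $Y_1, \ldots, Y_s$, on each of which the $\beta(X_i)$ add up to at least $B_0$. These blocks are generic by Lemma~\ref{Lem.Generic}. Since $\hat h$ is invariant under conjugation, we may permute them cyclically and assume that $r = R(Y_1)$ is the smallest of their spreads. Put $Z = Y_2 \cdots Y_s$. By Theorem~\ref{Thm.Linear} we have $R(Z) \geq c (s-1) r$.

Choose frames $P$, $Q$ with $\EE \int |P_v Y_1 Q_v|_v \leq 2r$. Take $k_0$ copies of $Y_1$ that are independent of each other and of $Z$. On the event that they are in general position we apply Lemma~\ref{Lem.Trace} with $g = Z$. Taking expectations and using~\eqref{Eq.Compare} and~\eqref{Eq.Error}, we find
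\[
  \frac{R(Z)}{2N} \leq C r + k_0 \, \EE \, \hat h(Y_1 Z) \, .
\]
If $B$, and hence $s$, is large enough, this gives $\EE \, \hat h(Y_1 Z) \geq c s r \geq c \varepsilon s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main.A}]
Let $G$ be any connected non-solvable algebraic group. Its quotient by the center is affine and not solvable, so $G$ has a simple quotient $G'$ of adjoint type. We regard $G'$ as an irreducible subgroup of $\SL(\Lie G')$. Passing from $G$ to $G'$ does not decrease $\beta$. As $\Lie G'$ is a quotient of $\Lie G$, it does not increase $\hat h \circ \Ad$. So the result follows from Theorem~\ref{Thm.Expectation} for $G'$.
\end{proof}

\begin{remark}
\label{Rem.hG}
We keep these groups $G$ and $G'$. In \cite[\S6]{SvS}, each $g \in G$ determines a Weyl orbit of points $s$ in a semi-abelian variety $\hat S$, and $\hat h_G(g)$ is the sum over this orbit of a non-negative function that differs from an ample height by a bounded amount. The eigenvalues of $g$ on $\Lie G'$ are the values at $s$ of finitely many fixed characters of $\hat S$. So their heights are $O(\hat h_G(g) + 1)$. Hence Theorem~\ref{Main.A} also holds for $\hat h_G$, with constants that depend on $G$ and $\hat h_G$.
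\end{remark}

\subsection{Lyapunov exponents}
\label{Subsect.Lyapunov}

\begin{proof}[Proof of Theorem~\ref{Main.B}]
We may assume that $\beta(\mu) > 0$. For large $n$, Theorem~\ref{Thm.Expectation} gives
\[
  c \, n \, \beta(\mu) \leq \EE \, \hat h(w_n) \leq \int \EE \log \|w_n\|_v \, .
\]
Only the places in a fixed finite set contribute. Divide by $n$ and let $n \to \infty$.
\end{proof}

\begin{corollary}
\label{Cor.Lattice}
Assume that $G$ is defined over $K$ and that $G(K_v)$ is compact for all archimedean places $v$ except one place $v_0$. If $\mu$ is a finitely supported probability measure on an arithmetic subgroup of $G(K)$, then
\[
  \lambda_{v_0}(\mu) \geq c \, \beta(\mu) \, [K : \QQ] \, .
\]
\end{corollary}

\begin{proof}
The arithmetic subgroup is bounded at every place $v \neq v_0$. Therefore $\ell(\mu) \leq 2 \lambda_{v_0}(\mu)/[K : \QQ]$.
\end{proof}

\begin{corollary}
\label{Cor.GLd}
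For all $d$ and $k$ there is $c(d,k) > 0$ with the following property. If $F \subseteq \GL_d(\Qbar)$ has $k$ elements, contains $1$ and generates a group $\Gamma$ that is not virtually solvable, then the uniform measure $\mu$ on $F$ satisfies $\ell(\mu) \geq c(d,k)$.
\end{corollary}

\begin{proof}
The semisimple quotient of the Lie algebra of the Zariski closure of $\Gamma$ is non-zero and has at most $d$ simple ideals. Let $\mathfrak{s}$ be one of them. The elements of $\Gamma$ that preserve $\mathfrak{s}$ and act on it by inner automorphisms form a subgroup $\Gamma_1$ of index $q \leq 6d$. Its image in the adjoint group $G \subseteq \SL(\mathfrak{s})$ is Zariski dense. Since $\mathfrak{s}$ is a subquotient of $\Mat_d$, the image $\bar g \in G$ of $g \in \Gamma_1$ satisfies
\begin{equation}
\label{Eq.Subquotient}
  \hat h(\bar g) \leq \int \log \bigl( \|g\|_v \|g^{-1}\|_v \bigr) \leq d \int \log \|g\|_v \, .
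\end{equation}
Here we used $\|g^{-1}\|_v \leq \|g\|_v^{d-1} / |\det g|_v$ and the product formula.

Let $\tau_n$ be the time of the $n$-th return of the walk to $\Gamma_1$. Then $w_{\tau_n}$ is a product of $n$ independent copies of $w_{\tau_1}$, and $\EE \tau_1 = q$ by Kac's formula. The directed Schreier graph of $\Gamma_1$ is strongly connected. Hence $\Gamma_1$ is generated by the directed loops of length at most $2q$ at the base vertex, and so by the values that $w_{\tau_1}$ takes when $\tau_1 \leq 2q$. These values include $1$, and each has probability at least $k^{-2q}$. Thus $\beta(\bar w_{\tau_1}) \geq k^{-12d}$.

The random variables $\frac1n \int \log \|w_{\tau_n}\|_v$ converge almost surely to $q \, \ell(\mu)$. They are bounded by a constant multiple of $\tau_n/n$, so they also converge in $L^1$. The claim now follows from~\eqref{Eq.Subquotient} and Theorem~\ref{Thm.Expectation}.
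\end{proof}

\section{Large deviations}

\begin{notation}
In this section $\mu$ is a finitely supported probability measure on $G \cap \SL_N(K)$ with $\beta(\mu) \geq \beta > 0$. We put $m_0 = \lceil B_0/\beta \rceil$ and $r = R(w_{m_0})$. Then $w_{m_0}$ is generic and $r \geq \varepsilon$.
\end{notation}

We use the following special case of the uniform anti-concentration theorem of Becker and Breuillard \cite{BB}. It applies because $G$, being connected and irreducible in $\SL_N$, is semisimple, and because a proper subspace of $\Mat_N$ cuts out a proper subvariety of $G$ of bounded degree.

\begin{theorem}[\cite{BB}]
\label{Thm.BB}
There are $c, C > 0$, depending only on $N$ and $\beta$, such that $\PP(w_n \in W) \leq C e^{-cn}$ for all $n$ and all proper linear subspaces $W \subseteq \Mat_N$.
\end{theorem}

\begin{theorem}
\label{Thm.LD}
Let $\Lambda \geq 1$ and assume that there is a frame $Q$ with $\int |Q_v^{-1} s Q_v|_v \leq \Lambda r$ for all $s$ in the support of $\mu$. Then
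\[
  \PP\bigl( \hat h(w_n) \leq c \, n r \bigr) \leq C e^{-cn} \qquad \textrm{for all $n$} \, ,
\]
where $c, C > 0$ depend only on $N$, $\beta$ and $\Lambda$.
\end{theorem}

\begin{proof}
In this proof all constants may depend on $N$, $\beta$ and $\Lambda$. At the place $v$ we measure a vector $\xi$ by $Q_v^{-1} \xi$ and a matrix $g$ by $Q_v^{-1} g Q_v$, and we suppress $Q$ from the notation. Accordingly, Lemmas~\ref{Lem.Cramer} and~\ref{Lem.Trace} are used with the frames $Q^{-1}$ and $Q$. Let $H(\xi) = \int \log \|\xi\|_v$ and $H(g) = \int \log \|g\|_v$. By hypothesis $\int |w_n|_v \leq n \Lambda r$. By Theorem~\ref{Thm.Linear}, \eqref{Eq.Compare} and~\eqref{Eq.Monotone}, there is $c_1 > 0$ with
\[
  \EE H(w_n) \geq R(w_n)/N \geq c_1 n r \qquad \textrm{for all $n \geq m_0$} \, .
\]

\begin{claim}
There is $m = m(N, \beta, \Lambda)$ such that $\EE H(w_m \xi) \geq H(\xi) + r$ for all $\xi \in K^N \setminus \{0\}$.
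\end{claim}

Let $\eta = c_1/(8\Lambda)$ and fix $k \geq N^2/\eta$. By Lemma~\ref{Lem.Generic} there is $L = L(N, \beta, \Lambda)$ such that $k$ independent copies $x_1, \ldots, x_k$ of $w_L$ are in general position with probability at least $1 - \eta$. Let $g$ be a copy of $w_n$ that is independent of them, and put
\[
  b_{i,v} = \log \|g\|_v + \log \|\xi\|_v - \log \|g x_i \xi\|_v \, .
\]
We always have $b_{i,v} \leq 2|g|_v + |x_i|_v$. If the $x_i$ are in general position, then Lemma~\ref{Lem.Cramer}\eqref{Lem.Cramer1}, applied to $\Phi(z) = g z \xi$, gives $b_{i,v} \leq C e_v$ for all but at most $\eta k$ indices $i$. We average over $i$, sum over $v$ and take expectations. By Lemma~\ref{Lem.Cramer}\eqref{Lem.Cramer2} and $r \geq \varepsilon$,
\[
  \EE H(w_n) + H(\xi) - \EE H(w_{n+L} \, \xi) \leq 4 \eta \, n \Lambda r + C r = \tfrac12 c_1 n r + C r \, ,
\]
where $C$ does not depend on $n$ or $\xi$. So the claim holds with $m = n + L$ once $n$ is large enough.

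Apply independent copies of $w_m$ successively to a fixed vector $\xi$. At each step $H$ changes by at most $m \Lambda r$, and by the claim its conditional mean increase is at least $r$. Since $H(w_n) \geq H(w_n \xi) - H(\xi)$, Azuma's inequality gives $c_2 > 0$ with
\begin{equation}
\label{Eq.Azuma}
  \PP\bigl( H(w_n) \leq c_2 n r \bigr) \leq C e^{-cn} \qquad \textrm{for all $n$} \, .
\end{equation}

Finally, let $0 < \gamma \leq 1/2$ and write $w_n = x g$, where $x$ is the product of the first $\lfloor \gamma n \rfloor$ factors. By~\eqref{Eq.Azuma} we have $H(g) \geq c_2 n r/2$ outside an event of probability at most $Ce^{-cn}$. Fix such a $g$, and let $S$ be the set of values of $x$ with $\hat h(xg) \leq \gamma n r$. If $S$ contains a basis of $\Mat_N$, then Lemmas~\ref{Lem.Trace} and~\ref{Lem.Cramer}\eqref{Lem.Cramer2} with $k = N^2$ give
\[
  \tfrac12 c_2 n r \leq H(g) \leq C (\gamma n r + 1) \, ,
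\]
with $C$ independent of $\gamma$. As $r \geq \varepsilon$, this is impossible if $\gamma$ is a small enough constant and $n$ is larger than a constant. In that case $S$ lies in a proper subspace of $\Mat_N$, and $\PP(x \in S) \leq C e^{-cn}$ by Theorem~\ref{Thm.BB}. The remaining values of $n$ are covered by increasing $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main.C}]
Let $\mu$ be the uniform measure on $F$. A coset that contains $F$ contains $1$ and is therefore a subgroup. So we may take $\beta = 1/|F|$. Choose frames $P$, $Q$ with $\EE \int |P_v w_{m_0} Q_v|_v \leq 2r$. Every $s \in F$, including $1$, is a value of $w_{m_0}$ of probability at least $|F|^{-m_0}$, and $|Q_v^{-1} s Q_v|_v \leq |P_v Q_v|_v + |P_v s Q_v|_v$. Hence
\[
  \hat h(F) \leq \int \max_{s \in F} |Q_v^{-1} s Q_v|_v \leq 4 |F|^{m_0} \, r \, .
\]
The lower bound now follows from Theorem~\ref{Thm.LD} with $\Lambda = 4|F|^{m_0}$. The upper bound holds for every word $w$ of length $n$, because $\rho_v(w) \leq \rho_v(F)^n$.
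\end{proof}

\begin{remark}
The number of letters can be traded for their heights. If $\int \log \|s\|_v \leq h_0$ for all $s$ in the support of $\mu$, then Theorem~\ref{Thm.LD} applies with $Q = 1$ and $\Lambda = \max(1, N h_0/\varepsilon)$. Thus $\PP(\hat h(w_n) \leq cn) \leq Ce^{-cn}$, where $c$ and $C$ depend only on $N$, $\beta$ and $h_0$, and neither on the size of the support nor on $K$.
\end{remark}

\end{document}
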